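\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{theorem*}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\SL}{\mathrm{SL}_2(\C)}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\boL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\tr}{Tr}

\title{Spin networks with holonomies and N\'eel order\\ in the AKLT model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

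\begin{abstract}
We study the valence bond (AKLT) antiferromagnets on $\Z^d$, whose ground states are SU$_2$ spin networks with a free leg at each vertex. We first evaluate these networks in the presence of holonomies by a Gaussian integral, and we combine gauge invariance with a folding argument to obtain an infrared bound. We then deduce that, in every dimension $d\ge 3$, all translation invariant ground states have N\'eel order. For the spin 3 model on the cubic lattice the staggered magnetization is larger than $1.96$.
\end{abstract}

\section{Introduction}

A valence bond state is a vector attached to a finite graph and an integer $M\ge 1$. One puts a spinor $\xi_x=(u_x,v_x)\in\C^2$ at each vertex and forms the polynomial
\begin{equation}\label{vbs}
\Psi=\prod_{\text{edges }xy}(u_xv_y-v_xu_y)^M .
\end{equation}
In other words, $\Psi$ is an SU$_2$ spin network whose edges have color $M$ and whose vertices each carry a free leg of the largest possible color.

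These vectors are the exact ground states of a quantum antiferromagnet. On $\Z^d$, each site carries a spin $\bS_x=(S^1_x,S^2_x,S^3_x)$ of magnitude $S=dM$. The Hamiltonian is the sum over the edges $e=xy$ of the orthogonal projectors $H_e$ onto the subspace where the total spin of $x$ and $y$ exceeds $2S-M$. By a \emph{ground state} we mean a state $\omega$ on the algebra of local observables such that $\omega(H_e)=0$ for all $e$.

The model with $M=1$ was introduced by Affleck, Kennedy, Lieb and Tasaki \cite{AKLT}, who showed that in dimension one it has a unique ground state, a spectral gap and exponentially decaying correlations. Correlations also decay exponentially on the hexagonal lattice \cite{AKLT,KLT}. In the opposite direction, they proved the following.

\begin{theorem*}[Affleck, Kennedy, Lieb and Tasaki, \cite{AKLT}]
On the Cayley tree of degree at least $5$, the model with $M=1$ has ground states with N\'eel order.
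\end{theorem*}

It has been expected since then that valence bond states also order on lattices of large enough dimension. Arovas, Auerbach and Haldane \cite{AAH} wrote the states in the form \eqref{vbs} and observed that $|\Psi|^2$ is the Boltzmann weight of a classical antiferromagnet at temperature $1/M$. This suggests order in dimension three for large $M$. The Monte Carlo simulations of Parameswaran, Sondhi and Arovas \cite{PSA} indicate that the case $M=1$ is delicate: there is order on the cubic lattice and none on the diamond lattice.

We know of no earlier proof of order on $\Z^d$. The usual tool is the infrared bound, due to Fr\"ohlich, Simon and Spencer \cite{FSS} for classical spins and to Dyson, Lieb and Simon \cite{DLS} for quantum ones. Its proof completes a square in a bilinear interaction. Here the quantum interaction has degree $2S$ in $\bS_x\cdot\bS_y$ and the classical one is a logarithm. In this article we obtain an infrared bound in another way, and settle the question for all $d\ge3$ and all $M\ge 1$.

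\subsection{N\'eel order}
Throughout, $d\ge3$. We set $\epsilon_x=(-1)^{x_1+\cdots+x_d}$, denote by $\dd k$ the Haar probability measure on $(\R/2\pi\Z)^d$ and put
$$\gamma(k)=\frac1d\sum_{i=1}^d\cos k_i,\qquad W_d=\int\frac{\dd k}{1-\gamma(k)}.$$
Watson \cite{Wa} computed $W_3=1.51638\ldots$ The sequence $W_d$ is non-increasing, by Jensen's inequality, because a mean of $d+1$ cosines is the average of the means of $d$ of them. As $S+1\ge4>2W_3$, we can define a positive number $\mu_*$ by
$$\mu_*^2=(S+1)(S+1-2W_d).$$

\begin{theorem}\label{main}
Let $d\ge3$, $M\ge1$, and let $\omega$ be any translation invariant ground state. Then the following limit exists and satisfies
$$\mu^2=\lim_{|x|\to\infty}\epsilon_x\,\omega(\bS_0\cdot\bS_x)\ \ge\ \mu_*^2>0 .$$
\end{theorem}

For the original model on the cubic lattice one has $S=3$ and $\mu_*=1.966\ldots$ In general $\mu\le S$, because $\bS_0\cdot\bS_x\le S^2$, so the bound is asymptotically exact when $S$ is large.

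For a finite set $B$, let $\bN_B=|B|^{-1}\sum_{x\in B}\epsilon_x\bS_x$. Let $T_L=(\Z/2L\Z)^d$ for $L\ge 2$, and let $\omega_L$ be the state defined on this torus by \eqref{vbs}. We call a translation by $x$ \emph{even} if $\epsilon_x=1$.

\begin{corollary}\label{cor}
Let $d\ge3$ and $M\ge1$.
\begin{enumerate}
\item For every non-empty finite set $B$, $\liminf_{L\to\infty}\omega_L(\bN_B\cdot\bN_B)\ge\mu_*^2$.
\item Every ground state which is invariant and ergodic under even translations has a staggered magnetization $\frac12\omega(\bS_0-\bS_{e_1})$ of length at least $\mu_*$. Such states exist with magnetization in any prescribed direction. In particular the SU$_2$ symmetry is broken and the ground state is not unique.
\item The spectral gap of the Hamiltonian on $T_L$ tends to $0$ as $L\to\infty$.
\end{enumerate}
\end{corollary}

\subsection{An infrared bound from holonomies}
These statements follow from an estimate on the structure factor.

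\begin{theorem}\label{infrared}
For every translation invariant ground state $\omega$ there are a number $\mu\ge0$ and a function $\varrho$ such that for all $x\in\Z^d$ and almost all $k$,
$$\epsilon_x\,\omega(\bS_0\cdot\bS_x)=\mu^2+\int e^{ik\cdot x}\varrho(k)\,\dd k,\qquad
0\le\varrho(k)\le(S+1)\frac{1+\gamma(k)}{1-\gamma(k)}.$$
\end{theorem}

We use the holonomy language of Costantino and March\'e \cite{CM}. They equip a spin network with holonomies in $\SL$ and evaluate it by a Gaussian integral over spinors, in which the holonomies only change the quadratic form. We treat the squared norm of $\Psi$ similarly; their closed formula for the generating series is not needed. Non-unitary holonomies become magnetic fields for the classical model of \cite{AAH}. A constant holonomy is a gauge transformation, so the corresponding field leaves the partition function exactly unchanged. This identity takes the place of the completion of the square.

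We then show that, at the level of the pressure, constant holonomies dominate all others. For this we use the chessboard estimate of Fr\"ohlich, Israel, Lieb and Simon \cite{FILS} both for coordinate mirrors and for diagonal ones, the latter on tilted tori as in \cite{Sh}. The idea of folding repeatedly until one edge is left comes from Hatami's H\"older inequality for hypercubes \cite{Ha} and its extension to finite reflection groups by Conlon and Lee \cite{CL}. The last step, from the infrared bound to long range order, is that of \cite{FSS}.

\subsection{Some questions}
\begin{itemize}
\item[-] In Corollary \ref{cor} the set $B$ is fixed before $L$ tends to infinity. Does the bound hold for $B=T_L$? Our argument loses boundary terms and does not give this.
\item[-] Are all ergodic ground states rotations of a single one?
\item[-] Extend Theorem \ref{infrared} to the diamond lattice, where order is expected for $M\ge2$.
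\end{itemize}

\section{Two descriptions of ground states}
The material of this section goes back to \cite{AAH,KLT}. We include proofs because we need it for arbitrary ground states. We write $n=2S=2dM$.

\subsection{Polynomial description}
Let $V_n$ be the space of homogeneous polynomials of degree $n$ in a row vector $\xi=(u,v)$, with the norm
$$\|\Phi\|^2=\int_{\C^2}|\Phi(\xi)|^2e^{-|\xi|^2}\frac{\dd\xi}{\pi^2}.$$
The group $\SL$ acts by $(\psi\Phi)(\xi)=\Phi(\xi\psi)$, and the subgroup SU$_2$ acts unitarily. If $\tau^1,\tau^2,\tau^3$ are the Pauli matrices, the self-adjoint spin operators $S^j$ are defined by requiring that $e^{hS^j}$ be the action of $e^{h\tau^j/2}$. The Hilbert space of a finite set $\Lambda$ is $V_n^{\otimes\Lambda}$, the space of polynomials which are homogeneous of degree $n$ in each $\xi_x$, $x\in\Lambda$. For an edge $e=xy$, oriented arbitrarily, we set $[e]=u_xv_y-v_xu_y$. This bracket is invariant under the diagonal action of $\SL$.

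\begin{lemma}\label{kernel}
Let $E$ be a set of edges with both ends in $\Lambda$. A vector $\Phi\in V_n^{\otimes\Lambda}$ satisfies $H_e\Phi=0$ for all $e\in E$ if and only if it is divisible by $\prod_{e\in E}[e]^M$.
\end{lemma}
\begin{proof}
In $V_n\otimes V_n$ the multiples of $[e]^M$ form a subrepresentation isomorphic to $V_{n-M}\otimes V_{n-M}$. By the Clebsch--Gordan rule it is the sum of the components of spin $0,\dots,2S-M$, which is the kernel of $H_e$. The brackets of distinct edges are non-proportional irreducible polynomials, and the lemma follows.
\end{proof}

By a \emph{torus} we mean a graph $T=\Z^d/\boL$, where $\boL\subset2\Z^d$ has finite index and has no non-zero vector of length less than $4$. It is a simple graph of degree $2d$. By Lemma \ref{kernel} and a comparison of degrees, the vector $\Psi_T=\prod_e[e]^M$ spans the kernel of the Hamiltonian of $T$. In particular every limit point of the states $\omega_L$ is a translation invariant ground state on $\Z^d$.

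\subsection{Probabilistic description}
The Hopf map sends $\xi\ne0$ to the point $s(\xi)$ of the unit sphere $\Sph$ with coordinates $s^j=\xi\tau^j\xi^*/|\xi|^2$. We denote by $\dd s$ the uniform probability measure on $\Sph$ or on its powers. For unit spinors one has
$$|[e]|^{2M}=K(s_x,s_y),\quad\text{where }K(s,s')=\Big(\frac{1-s\cdot s'}{2}\Big)^M\text{ and }s_x=s(\xi_x).$$

A unit vector $\Phi\in V_n^{\otimes\Lambda}$ defines the probability measure $|\Phi|^2\prod_xe^{-|\xi_x|^2}\dd\xi_x/\pi^2$. Let $\nu_\Phi$ be its image on $(\Sph)^\Lambda$. By homogeneity, the density of $\nu_\Phi$ is a constant multiple of $|\Phi|^2$ evaluated on unit spinors.

Given a state $\omega$ on $\Z^d$, write its restriction to $\Lambda$ as a convex combination of unit vectors $\Phi_i$ with weights $p_i>0$. The measure $\sum_ip_i\nu_{\Phi_i}$ depends only on the density matrix. These measures are compatible when $\Lambda$ varies, since integrating over $\xi_x$ amounts to taking a partial trace. They define a probability measure $\nu_\omega$ on $(\Sph)^{\Z^d}$, which is translation invariant if $\omega$ is.

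Let $\partial\Lambda$ be the set of sites outside $\Lambda$ and adjacent to it. For $b\in(\Sph)^{\partial\Lambda}$, let $\nu^b_\Lambda$ be the probability measure on $(\Sph)^\Lambda$ with density proportional to $\prod K(s_x,s_y)$. Here the product is over the edges meeting $\Lambda$, and $s=b$ on $\partial\Lambda$.

\begin{proposition}\label{gibbs}
If $\omega$ is a ground state, the marginal of $\nu_\omega$ on a finite set $\Lambda$ is a mixture of the measures $\nu_\Lambda^b$.
\end{proposition}
\begin{proof}
Decompose the restriction of $\omega$ to $\Lambda\cup\partial\Lambda$ as above. Each $\Phi_i$ is killed by $H_e$ for every edge $e$ meeting $\Lambda$. By Lemma \ref{kernel}, $\Phi_i=R_i\prod_e[e]^M$, the product being over these edges. This product already has degree $n$ at each site of $\Lambda$, so $R_i$ depends only on the spinors of $\partial\Lambda$. Hence the law of $s|_\Lambda$ given $s|_{\partial\Lambda}=b$ is $\nu^b_\Lambda$.
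\end{proof}

A \emph{field} on a torus $T$ is a family $f=(f_x)_{x\in T}$ of continuous real functions on $\Sph$. We set
$$Z_T(f)=\int\prod_{e=xy}K(s_x,s_y)\prod_xe^{f_x(s_x)}\,\dd s .$$
The measure $\nu_T$ attached to $\Psi_T/\|\Psi_T\|$ satisfies $\nu_T(e^{\sum_xf_x(s_x)})=Z_T(f)/Z_T(0)$.

\section{Holonomies via Gaussian integrals}

\subsection{Holonomies at the vertices}
For $\psi\in\SL$ define a positive function $q_\psi$ on $\Sph$ by
$$q_\psi(s(\xi))=\frac{|\xi\psi^{-1}|^2}{|\xi|^2}.$$
One has $q_1=1$, and for real $h$,
\begin{equation}\label{boost}
q_\psi(s)=\cosh h-s^j\sinh h\quad\text{if }\psi=e^{h\tau^j/2}.
\end{equation}

\begin{proposition}\label{gauss}
For any unit vector $\Phi\in V_n^{\otimes\Lambda}$ and any $\psi:\Lambda\to\SL$,
$$\Big\|\Big(\bigotimes_x\psi_x\Big)\Phi\Big\|^2=\nu_\Phi\Big(\prod_xq_{\psi_x}(s_x)^{-n-2}\Big).$$
\end{proposition}
\begin{proof}
In the Gaussian integral defining the left hand side, substitute $\eta_x=\xi_x\psi_x$. The Jacobian is $\prod_x|\det\psi_x|^2=1$, so the holonomy only modifies the quadratic form, and the integral becomes
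$$\int|\Phi(\eta)|^2\prod_x\exp\big(-q_{\psi_x}(s(\eta_x))|\eta_x|^2\big)\frac{\dd\eta_x}{\pi^2}.$$
The radial integral at $x$ is $\int_0^\infty r^{2n+3}e^{-qr^2}\dd r$, which is $q^{-n-2}$ times its value for $q=1$.
\end{proof}

By \eqref{boost}, for any state $\omega$ and any finitely supported real family $(h_x)$,
$$\omega\big(e^{2\sum_xh_xS_x^j}\big)=\nu_\omega\Big(\prod_x(\cosh h_x-s_x^j\sinh h_x)^{-n-2}\Big).$$
Differentiating in $h_x$ and $h_y$ at $0$ and summing over $j$, we recover a formula of \cite{AAH}:
\begin{equation}\label{dictionary}
\omega(\bS_x\cdot\bS_y)=(S+1)^2\,\nu_\omega(s_x\cdot s_y)\quad\text{for }x\ne y.
\end{equation}

\subsection{Holonomies on the edges}
We now share the exponent $n+2$ equally between the $2d$ half-edges at a vertex, and let the holonomy depend on the edge.

\begin{definition}
Set $\beta=\frac{n+2}{2d}=\frac{S+1}{d}$. An \emph{edge holonomy} is a map $\psi$ from the edges of a torus or of $\Z^d$ to $\SL$. Its field and its weight are
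$$f^\psi_x=-\beta\sum_{e\ni x}\log q_{\psi_e},\qquad
F_\psi(s)=e^{\sum_xf_x^\psi(s_x)}=\prod_e\prod_{x\in e}q_{\psi_e}(s_x)^{-\beta}.$$
On $\Z^d$ we use $F_\psi$ only when $\psi_e=1$ for all but finitely many $e$.
\end{definition}

\begin{corollary}[Gauge invariance]\label{gauge}
If $\psi$ is a constant edge holonomy on a torus $T$, then $Z_T(f^\psi)=Z_T(0)$.
\end{corollary}
\begin{proof}
If the constant is $g$, then $F_\psi=\prod_xq_g(s_x)^{-n-2}$. By Proposition \ref{gauss}, $\nu_T(F_\psi)=\|g^{\otimes T}\Psi_T\|^2/\|\Psi_T\|^2$. This equals $1$ because $g^{\otimes T}$ fixes every bracket.
\end{proof}

\section{A domination inequality for edge holonomies}
The aim of this section is the following estimate.

\begin{theorem}\label{domination}
Let $A\subset\SL$ be a finite set. There is a sequence $\delta_L\to0$ such that every edge holonomy $\psi$ on $T_L$ with values in $A$ satisfies
$$\nu_{T_L}(F_\psi)\le e^{\delta_L|T_L|}.$$
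\end{theorem}

We treat holonomies of period two in Subsections \ref{fold} and \ref{reduce}, and the general case in Subsection \ref{general}.

Let $Q=(\Z/2\Z)^d$ be the hypercube, viewed as a simple graph of degree $d$. Reduction modulo $2$, written $x\mapsto\bar x$, is a graph homomorphism from any torus to $Q$. Fields and edge holonomies on $Q$ can therefore be pulled back to all tori. If $\psi$ is defined on the edges of $Q$, the field of its pull-back comes from the field
\begin{equation}\label{fieldQ}
f^\psi_x=-2\beta\sum_{e\in E(Q),\ e\ni x}\log q_{\psi_e},\qquad x\in Q .
\end{equation}
By Lemma \ref{pressure} of the appendix, any field $f$ on $Q$ has a \emph{pressure}
$$P(f)=\lim_{L\to\infty}\frac1{|T|}\log Z_T(f),\qquad T=\Z^d/L\boL,$$
which does not depend on the lattice $\boL\subset2\Z^d$. This lets us use a different torus for each family of mirrors.

\subsection{Folding the hypercube}\label{fold}
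Choose two indices $i\ne j$ and $\delta\in\{0,1\}$. Split $Q$ into three parts:
$$Q^0=\{x_i+x_j=\delta\},\quad Q^+=\{x\notin Q^0:x_i=0\},\quad Q^-=\{x\notin Q^0:x_i=1\}.$$
The map $\theta$ which replaces $(x_i,x_j)$ by $(x_j+\delta,x_i+\delta)$ is an involutive automorphism of $Q$. It fixes $Q^0$ pointwise and exchanges $Q^+$ and $Q^-$ by adding $e_i+e_j$. No edge joins $Q^+$ to $Q^-$. Hence the map $\varphi^\pm$, equal to the identity on $Q^0\cup Q^\pm$ and to $\theta$ on $Q^\mp$, is a graph homomorphism. We call the maps $\varphi^\pm$ \emph{folds}. They preserve the parity of vertices and satisfy $\varphi^\pm\circ\theta=\varphi^\pm$.

\begin{proposition}\label{folding}
For any edge holonomy $\psi$ on $Q$,
$$P(f^\psi)\le\tfrac12P(f^{\psi\circ\varphi^+})+\tfrac12P(f^{\psi\circ\varphi^-}).$$
\end{proposition}
\begin{proof}
Write $f=f^\psi$ and $f^\pm=f^{\psi\circ\varphi^\pm}$. We first check that
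\begin{equation}\label{split}
f^\pm_{\theta x}=f^\pm_x,\qquad f=f^\pm\text{ on }Q^\pm,\qquad f=\tfrac12(f^++f^-)\text{ on }Q^0.
\end{equation}
The first identity follows from $\varphi^\pm\circ\theta=\varphi^\pm$. The second holds because $\varphi^\pm$ fixes all edges meeting $Q^\pm$. At a vertex of $Q^0$, the edges in directions other than $i,j$ are fixed by both folds. The two remaining edges $e^+$ and $e^-$ lead to $Q^+$ and $Q^-$, and $\varphi^\pm$ sends both of them to $e^\pm$. With \eqref{fieldQ} this gives the third identity.

Let $T$ be the torus with periods $2L(e_i+e_j)$, $2L(e_i-e_j)$ and $2Le_l$ for $l\ne i,j$. The functions $a=x_i+x_j$ and $b=x_i-x_j$ are well defined modulo $4L$. Take as mirrors the hyperplanes on which $a$ or $b$ equals a given element of $\delta+2\Z$. These are two orthogonal families of $2L$ mirrors each. The reflections are
$$(x_i,x_j)\mapsto(m-x_j,m-x_i)\quad\text{and}\quad(x_i,x_j)\mapsto(x_j+m,x_i-m),\qquad m\in\delta+2\Z.$$
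They are automorphisms of $T$, and each of them induces $\theta$ on $Q$. No edge crosses a mirror, since $a$ and $b$ change by at most $1$ along an edge. So Lemma \ref{chess} applies.

At any site, $a$ and $b$ have the same parity. If $\bar x\in Q^0$, then $x$ lies on two mirrors and belongs to four cells, and we set $\lambda_x=\frac14$. Otherwise $x$ is interior to one cell, and we set $\lambda_x=1$. The interior sites of a cell have the same $a$ and $b$, so they all project to $Q^+$ or all project to $Q^-$. We call the cell positive or negative accordingly. Adjacent cells are exchanged by a reflection and therefore have opposite signs. For a cell $c$ of sign $\pm$, put
$$G_c(s)=\exp\Big(\sum_{x\in c}\lambda_xf^\pm_{\bar x}(s_x)\Big).$$
A site above $Q^0$ belongs to two positive and two negative cells. Hence \eqref{split} gives $\prod_cG_c=e^{\sum_xf_{\bar x}(s_x)}$. As $f^\pm$ is invariant under $\theta$, the product of the reflected copies of $G_c$ in all cells is $e^{\sum_xf^\pm_{\bar x}(s_x)}$. Half of the cells are positive, so Lemma \ref{chess} yields
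$$Z_T(f)\le Z_T(f^+)^{1/2}Z_T(f^-)^{1/2}.$$
It remains to take logarithms, divide by $|T|$ and let $L$ tend to infinity.
\end{proof}

\subsection{Reduction to a constant holonomy}\label{reduce}

\begin{lemma}\label{oneedge}
Some composition of folds sends all edges of $Q$ to a single edge.
\end{lemma}
\begin{proof}
Two distinct vertices $x,y$ of the same parity differ in at least two coordinates $i,j$. Then $x_i+x_j=y_i+y_j$, and we choose $\delta$ different from this value. One of $x,y$ lies in $Q^+$ and the other in $Q^-$. The fold which fixes $x$ sends $y$ to $y+e_i+e_j$, so it reduces their distance by $2$. Repeating this, we find a composition of folds which identifies $x$ and $y$.

Now take a composition of folds whose image has as few vertices as possible. By the above, its image cannot contain two vertices of the same parity. It therefore consists of the two ends of one edge.
\end{proof}

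\begin{proposition}\label{periodic}
For any edge holonomy $\psi$ on $Q$, one has $P(f^\psi)\le P(0)$.
\end{proposition}
\begin{proof}
Consider the finitely many edge holonomies on $Q$ whose values are among those of $\psi$. Let $\mathcal M$ be the set of those with the largest pressure. If $\chi\in\mathcal M$, Proposition \ref{folding} shows that $\chi\circ\varphi\in\mathcal M$ for every fold $\varphi$. The same then holds for every composition of folds. By Lemma \ref{oneedge}, $\mathcal M$ contains a constant holonomy. Its pressure is $P(0)$ by Corollary \ref{gauge}.
\end{proof}

\subsection{Proof of Theorem \ref{domination}}\label{general}
On $T_L$ take as mirrors all hyperplanes on which a coordinate equals a given integer. The cells are the $|T_L|$ unit cubes, and each edge lies in $2^{d-1}$ of them. Thus $F_\psi=\prod_cG_c$, where
$$G_c(s)=\prod_{e\subset c}\prod_{x\in e}q_{\psi_e}(s_x)^{-\beta/2^{d-1}}.$$
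Reduction modulo $2$ identifies a cube $c$ with $Q$, so the restriction of $\psi$ to $c$ is an edge holonomy $\psi^c$ on $Q$. The reflections induce the identity on $Q$. Hence the product of the reflected copies of $G_c$ is the weight of the pull-back of $\psi^c$. Lemma \ref{chess} gives
$$\nu_{T_L}(F_\psi)\le\prod_c\Big(\frac{Z_{T_L}(f^{\psi^c})}{Z_{T_L}(0)}\Big)^{1/|T_L|}\le\max_{\chi:E(Q)\to A}\frac{Z_{T_L}(f^{\chi})}{Z_{T_L}(0)}.$$
The maximum is over a finite set which does not depend on $L$ or $\psi$. The theorem now follows from Proposition \ref{periodic}.\qed

\section{Asymptotics of correlations}
In this section $\omega$ is a translation invariant ground state and $\nu=\nu_\omega$. We transfer Theorem \ref{domination} to $\nu$ in Subsection \ref{local} and expand the result to second order in Subsection \ref{second}. Subsections \ref{fourier} and \ref{collect} complete the proofs.

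\subsection{A local inequality}\label{local}

\begin{proposition}\label{localineq}
Let $\psi^+$ and $\psi^-$ be edge holonomies on $\Z^d$, equal to $1$ on all but finitely many edges. Then
$$\nu\Big(\log\frac{F_{\psi^+}+F_{\psi^-}}2\Big)\le0 .$$
\end{proposition}
\begin{proof}
Let $A$ be the finite set of values of $\psi^+$ and $\psi^-$, which contains $1$. Identify the sites of $\Lambda_L=\{-L,\dots,L-1\}^d$ with those of $T_L$. Let $\psi$ be an edge holonomy with values in $A$ which is trivial on all edges not contained in $\Lambda_L$. Its field is bounded in terms of $A$ only.

The measures $\nu_{T_L}$ and $\nu^b_{\Lambda_L}$ are both obtained from the box $\Lambda_L$ by adding $O(L^{d-1})$ factors $K$. Apply Lemma \ref{edge} to the numerators and denominators of $\nu^b_{\Lambda_L}(F_\psi)$ and $\nu_{T_L}(F_\psi)$. We find that the ratio of these two numbers is $e^{O(L^{d-1})}$, uniformly in $b$ and $\psi$. By Proposition \ref{gibbs} and Theorem \ref{domination},
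\begin{equation}\label{subexp}
\nu(F_\psi)\le e^{o(L^d)}\quad\text{uniformly in such }\psi .
\end{equation}

Choose a box $B$ of side $\ell$ containing all edges on which $\psi^+$ or $\psi^-$ is non-trivial. Let $I_L$ be the set of $z\in\ell\Z^d$ such that $z+B\subset\Lambda_L$. These translates of $B$ are disjoint, and $|I_L|\sim(2L/\ell)^d$. Put $U=\frac12(F_{\psi^+}+F_{\psi^-})$ and let $U_z$ be its translate by $z$. When expanded, the product $\prod_{z\in I_L}U_z$ is an average of $2^{|I_L|}$ weights $F_\psi$ to which \eqref{subexp} applies. By translation invariance and Jensen's inequality,
$$|I_L|\,\nu(\log U)\le\log\nu\Big(\prod_{z\in I_L}U_z\Big)\le o(L^d).$$
We conclude by letting $L$ tend to infinity.
\end{proof}

\subsection{Expansion to second order}\label{second}

\begin{proposition}\label{variation}
For any finitely supported real function $g$ on the edges of $\Z^d$,
$$\nu\Big(\Big|\sum_{e=xy}g_e(s_x+s_y)\Big|^2\Big)\le\frac4\beta\sum_eg_e^2 .$$
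\end{proposition}
\begin{proof}
Fix $j\in\{1,2,3\}$ and set $\psi^\pm_e=\exp(\pm tg_e\tau^j/2)$ for real $t$. We use \eqref{boost} and the expansion
$$-\log(\cosh h-s^j\sinh h)=hs^j-\frac{h^2}2\big(1-(s^j)^2\big)+O(h^3).$$
It gives $\log F_{\psi^\pm}=\pm t\beta X_j-\frac12t^2\beta Y_j+O(t^3)$, uniformly in $s$, where
$$X_j=\sum_{e=xy}g_e(s_x^j+s_y^j),\qquad Y_j=\sum_{e=xy}g_e^2\big(2-(s_x^j)^2-(s_y^j)^2\big).$$
Therefore
$$\log\frac{F_{\psi^+}+F_{\psi^-}}2=\frac{t^2}2\big(\beta^2X_j^2-\beta Y_j\big)+O(t^3).$$
Letting $t\to0$ in Proposition \ref{localineq}, we get $\beta\,\nu(X_j^2)\le\nu(Y_j)$. We sum over $j$ and note that $Y_1+Y_2+Y_3=4\sum_eg_e^2$.
\end{proof}

\subsection{Proof of Theorem \ref{infrared}}\label{fourier}
Set $\sigma_x=\epsilon_xs_x$. The kernel $\nu(\sigma_x\cdot\sigma_y)$ is positive semi-definite and depends only on $x-y$. By Bochner's theorem it equals $\int e^{ik\cdot(x-y)}\dd\kappa(k)$ for a probability measure $\kappa$ on $(\R/2\pi\Z)^d$.

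Let $w$ be a finitely supported real function on $\Z^d$, and take $g_e=\epsilon_xw_x+\epsilon_yw_y$ for $e=xy$. Then $g_e^2=(w_x-w_y)^2$ and
$$\sum_{e=xy}g_e(s_x+s_y)=\sum_{e=xy}(w_x-w_y)(\sigma_x-\sigma_y)=\sum_x(-\Delta w)_x\,\sigma_x ,$$
where the lattice Laplacian $-\Delta$ has symbol $2d(1-\gamma)$. Proposition \ref{variation} becomes
$$\int4d^2(1-\gamma)^2|\hat w|^2\,\dd\kappa\le\frac4\beta\int2d(1-\gamma)|\hat w|^2\,\dd k .$$
Both sides are real symmetric quadratic forms in $w$, so the inequality holds for complex $w$ as well. By uniform approximation, $|\hat w|^2$ may be replaced by any non-negative continuous function. Since $\beta d=S+1$, we obtain the inequality of measures
$$(1-\gamma)^2\,\dd\kappa\le\frac{2}{S+1}(1-\gamma)\,\dd k .$$
The function $1-\gamma$ vanishes only at $k=0$. Hence $\kappa$ is the sum of an atom of some mass $m^2$ at $0$ and a measure $r(k)\dd k$, with
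$$0\le r\le\frac{2}{(S+1)(1-\gamma)}.$$

Put $\mu=(S+1)m$ and $\varrho=(S+1)^2r-(S+1)$. The formula of Theorem \ref{infrared} holds for $x\ne0$ by \eqref{dictionary}. It holds for $x=0$ because $\bS_0\cdot\bS_0=(S+1)^2-(S+1)$. The upper bound on $r$ gives the upper bound on $\varrho$. Finally $\varrho\ge0$, because the kernel $\epsilon_x\epsilon_y\,\omega(\bS_x\cdot\bS_y)$ is positive semi-definite.\qed

\subsection{Collecting the consequences}\label{collect}

\begin{proof}[Proof of Theorem \ref{main}]
The function $\varrho$ is integrable, so the limit exists and equals $\mu^2$ by the Riemann--Lebesgue lemma. Taking $x=0$ in Theorem \ref{infrared}, we find
$$\mu^2=S(S+1)-\int\varrho\,\dd k\ge S(S+1)-(S+1)(2W_d-1)=\mu_*^2 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $\varrho\ge0$, every translation invariant ground state satisfies
\begin{equation}\label{block}
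\omega(\bN_B\cdot\bN_B)=\mu^2+\int\Big|\frac1{|B|}\sum_{x\in B}e^{ik\cdot x}\Big|^2\varrho(k)\,\dd k\ge\mu_*^2 .
\end{equation}
Applying this to the limit points of $(\omega_L)$ proves the first item.

Let $\omega$ be a ground state which is invariant and ergodic under even translations. Ergodicity implies that the variance of the average of a local observable over the even translations in a cube tends to $0$ as the cube grows (see \cite[Section 4.3]{BR}). For a large cube $B$, the observable $\bN_B$ differs by $o(1)$ in norm from this average of $\frac12(\bS_0-\bS_{e_1})$. Hence
$$\omega(\bN_B\cdot\bN_B)\to\big|\tfrac12\omega(\bS_0-\bS_{e_1})\big|^2 .$$
The translate of $\omega$ by $e_1$ gives the same limit. The mean of these two states is a translation invariant ground state, so \eqref{block} shows that the limit is at least $\mu_*^2$. The ground states form a non-empty closed face of the compact convex set of states invariant under even translations. By the Krein--Milman theorem this face has an extreme point, which is ergodic. The $H_e$ are invariant under SU$_2$, so we can rotate its magnetization to any direction. This proves the second item.

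For the third item we use the exponential clustering theorem \cite{HK,NS}. It states that if the ground state on $T_L$ is unique and the gap is at least $a>0$, then the truncated correlations of one-site observables of norm $1$ at distance $D$ are at most $Ce^{-cD}$, where $C,c>0$ depend on $a$ and the interaction but not on $L$. We have $\omega_L(\bS_x)=0$ by SU$_2$ invariance. If the gap stayed above $a$ along a subsequence, a limit point of the $\omega_L$ would have $\mu=0$. This contradicts Theorem \ref{main}.
\end{proof}

\appendix
\section{Boundary terms and pressure}
The weight $K$ vanishes on the diagonal, so the usual bounds on boundary terms need a short argument. Consider an integral
$$Z=\int\prod_{e=xy}K(s_x,s_y)\prod_xe^{f_x(s_x)}\,\dd s$$
over finitely many free spins. Each factor $K$ joins two distinct free spins, or a free spin and a fixed one. We assume that each free spin occurs in at most $2d$ such factors and that $|f_x|\le R$.

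\begin{lemma}\label{edge}
If $Z'$ is obtained from $Z$ by deleting one factor $K$, then
$$0\le\log Z'-\log Z\le Me^{2R+2dM}.$$
\end{lemma}
\begin{proof}
The first inequality holds because $K\le1$. For fixed $s'$, the variable $(1-s\cdot s')/2$ is uniform on $[0,1]$, so $\int\log K(s,s')\,\dd s=-M$. Let $\nu'$ be the probability measure defined by $Z'$, and let $s_x$ be a free spin of the deleted factor $K(s_x,s_y)$. Under $\nu'$, the conditional density of $s_x$ given the other spins is a quotient. Its numerator is at most $e^R$, and its denominator is at least $e^{-R-2dM}$ by Jensen's inequality. Using Jensen's inequality once more, we get
$$\log(Z'/Z)\le\nu'\big(-\log K(s_x,s_y)\big)\le Me^{2R+2dM}.\qedhere$$
\end{proof}

\begin{lemma}\label{pressure}
Let $f$ be a field on $Q$, let $\boL\subset2\Z^d$ have finite index and let $T=\Z^d/L\boL$. Then $|T|^{-1}\log Z_T(f)$ has a limit as $L\to\infty$, which does not depend on $\boL$.
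\end{lemma}
\begin{proof}
Let $\ell$ be even. Let $p_\ell$ be $\ell^{-d}$ times the logarithm of the integral for the box $\{0,\dots,\ell-1\}^d$ with its internal edges and the field $f$. Consider the translates of this box by $\ell\Z^d$ which lie in a fundamental parallelepiped of $L\boL$. They carry the same field, and they cover all sites of $T$ except a proportion $O(\ell/L)$. Delete all edges which are not internal to one of these boxes. By Lemma \ref{edge},
$$\big|\,|T|^{-1}\log Z_T(f)-p_\ell\big|\le C(1/\ell+\ell/L),$$
where $C$ does not depend on $\ell$ or $L$. Letting $L$ and then $\ell$ tend to infinity, we see that $p_\ell$ converges and that its limit is the limit of the statement.
\end{proof}

\section{The chessboard estimate}
We use the estimate of \cite{FILS} only for mirrors passing through sites. In that case it requires nothing of $K$ beyond symmetry and non-negativity.

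Let $T=\Z^d/\boL$ be a torus such that $\boL$ has an orthogonal basis $a_1,\dots,a_d$. View $T$ inside the flat torus $\R^d/\boL$. For each $i$ in some set of indices, suppose given an even number of equally spaced hyperplanes orthogonal to $a_i$, called \emph{mirrors}. We assume the following:
\begin{itemize}
\item[-] The reflection in each mirror is an automorphism of the graph $T$.
\item[-] No edge crosses a mirror: an edge meeting a mirror lies in it or meets it at an endpoint.
\end{itemize}
The mirrors cut the flat torus into $N$ closed \emph{cells}, which are permuted simply transitively by the group generated by the reflections. If $G$ is a function of the spins in one cell, we denote by $G^\sharp$ the product of its $N$ images under this group.

\begin{lemma}[\cite{FILS}]\label{chess}
For each cell $c$, let $G_c$ be a positive continuous function of the spins in $c$. Then
$$\nu_T\Big(\prod_cG_c\Big)\le\prod_c\nu_T(G_c^\sharp)^{1/N}.$$
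\end{lemma}
\begin{proof}
Consider first one family of $2m$ mirrors. To the $l$-th slab associate a kernel $k_l$ between the spins on its two bounding mirrors, as follows. Take the product of the functions $G_c$ of the slab and of the factors $K$ of its edges, with $K^{1/2}$ in place of $K$ for edges lying in a mirror. Then integrate over the interior spins. We have
$$Z_T(0)\,\nu_T\Big(\prod_cG_c\Big)=\tr(k_1\cdots k_{2m})\le\prod_{l=1}^{2m}\big(\tr(k_lk_l^*)^m\big)^{1/2m}$$
by H\"older's inequality for Schatten norms. The trace of $(k_lk_l^*)^m$ is the integral in which the functions of the $l$-th slab have been reflected into all slabs. It is again an integral of a product of cell functions. Applying the same argument to the other families in turn gives the lemma.
\end{proof}

\end{document}
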